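\documentclass[reqno,12pt]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem*{theoAx}{Ax's theorem}

\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\title{A dichotomy for point counts modulo powers of the characteristic in families of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to S$ be any morphism of schemes of finite type over $\Z$, let $d=\dim S_\Q$ and let $k\geq 1$. We prove that the number of $s\in S(\F_q)$ for which $\#X_s(\F_q)$ lies in a given class modulo $p^k$ is $(m/M+o(1))q^d$ as the characteristic $p$ of $\F_q$ tends to infinity, where $m$ is an integer and $M$ depends only on the family. For a smooth projective family with connected monodromy, either the point count is generically constant modulo $p^k$ or every class is rare. Both statements are uniform in $q$ and include the case $q=p$. We deduce that the class number of a random curve of fixed genus over $\F_q$ is divisible by $p$ with probability $O(p^{-\delta})$, and that almost all forms of fixed degree at least $3$ in at least three variables attain Ax's bound, except for quaternary cubics. The proofs combine crystalline cohomology with a version of Stepanov's method for Fuchsian systems.
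\end{abstract}

\maketitle

\section{Introduction}

Let $X\to S$ be a family of varieties defined over $\Z$ and let $\F_q$ be a finite field of characteristic $p$. This article concerns the values of the function
$$
S(\F_q)\longrightarrow\Z/p^k\Z,\qquad s\longmapsto\#X_s(\F_q)\bmod p^k,
$$
when the family and $k$ are fixed and $p$ is large.

The oldest example is the Legendre family $E_t:y^2=x(x-1)(x-t)$, for which
\begin{equation}\label{Legendre}
\#E_t(\F_p)\equiv 1-(-1)^{(p-1)/2}\sum_{i=0}^{(p-1)/2}\binom{(p-1)/2}{i}^2t^i\mod p.
\end{equation}
The right-hand side has degree $(p-1)/2$, so its degree does not prevent it from taking one value on half of $\F_p$. Such concentration does occur in other families: the curves $y^2=x^3+t$, $t\in\F_p^\times$, have at most six different point counts. It does not occur in \eqref{Legendre}, because Hasse's bound shows that the residue determines the point count for large $p$, and the point counts obey the Sato--Tate law.
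\medskip

This argument breaks down when the point count ranges over an interval much longer than $p$. That is the case for the class number $h(C)=\#\mathrm{Jac}(C)(\F_q)$ of a curve of large genus. The model of Cais, Ellenberg and Zureick-Brown \cite{CEZ}, which extends the Cohen--Lenstra heuristics to the characteristic, suggests that $p$ divides $h(C)$ with probability about $1/p$. To our knowledge, it was not known, for a given genus $g\geq4$, that this probability tends to $0$ for curves over $\F_p$. We prove this in every genus, as a case of a law which holds in all families.

\subsection{Definition of the frequencies}

Throughout, $q$ is a power of a prime $p$, $\F$ is an algebraic closure of $\F_p$ and $W$ is its ring of Witt vectors. A \emph{family} is a morphism $X\to S$ of schemes of finite type over $\Z$ such that $d:=\dim S_\Q\geq1$. For $k\geq1$ and $a\in\Z$, we set
$$
\nu_{q,k}(a):=q^{-d}\,\#\{s\in S(\F_q)\,:\,\#X_s(\F_q)\equiv a\bmod p^k\}.
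$$

We call the family \emph{smooth} if $S_\Q$ is smooth and geometrically connected and $X_\Q\to S_\Q$ is smooth and projective. Its \emph{monodromy group} is then the Zariski closure of the image of $\pi_1(S(\mathbb{C}),s)$ acting on $\bigoplus_iH^i(X_s(\mathbb{C}),\mathbb{C})$. We write $\g$ for the Lie algebra of this group.

\subsection{Statement of the results}

The first theorem has no geometric hypothesis.

\begin{theo}\label{general}
For every family there is an integer $M\geq1$ with the following property. For each $k\geq1$, the distance from $\nu_{q,k}(a)$ to $\frac1M\Z$ tends to $0$ as $p\to\infty$, uniformly in $q$ and $a$.
\end{theo}

In particular, a bounded number of classes have a frequency close to a positive rational number, and each of the other classes has frequency $o(1)$. When the monodromy is connected, the two behaviours exclude each other.

\begin{theo}\label{dicho}
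Consider a smooth family with connected monodromy group. There is an open subscheme $S_0\subset S$, with $S_{0,\Q}\neq\emptyset$, and for each $k\geq 1$ a function $\varepsilon(p)$ tending to $0$, such that for all large $p$ and all $q$ one of the following holds.
\begin{itemize}
\item[$(i)$] The class of $\#X_s(\F_q)$ modulo $p^k$ is the same for all $s\in S_0(\F_q)$.
\item[$(ii)$] We have $\nu_{q,k}(a)\leq\varepsilon(p)$ for all $a\in\Z$.
\end{itemize}
If $\g$ is simple, one can take $\varepsilon(p)=O(p^{-\delta})$, where $\delta>0$ depends only on the family.
\end{theo}

For the usual families of Jacobians, the second alternative holds already for $k=1$.

\begin{theo}\label{curves}
Let $g\geq2$. Choose a curve $C$ over $\F_q$ uniformly in one of the following sets:
\begin{itemize}
\item[$(a)$] the isomorphism classes of smooth projective geometrically connected curves of genus $g$;
\item[$(b)$] the curves $y^2=f(x)$, with $f$ monic and squarefree of degree $2g+1$, respectively $2g+2$;
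\item[$(c)$] the smooth plane curves of degree $e$, if $g=(e-1)(e-2)/2$.
\end{itemize}
There is $\delta=\delta(g)>0$ such that, for all large $p$, all $q$ and all $a\in\Z$, the probability that $h(C)\equiv a\bmod p$ is $O_g(p^{-\delta})$.
\end{theo}

For hypersurfaces of low degree, the first $p$-adic digits of the point count are constant. Given a form $F$ of degree $e$ in $n+2$ variables over $\F_q$, let $Z(F)$ be the number of its zeros in $\F_q^{n+2}$, and set $\mu:=\lceil(n+2)/e\rceil-1$.

\begin{theoAx}[\cite{Ax}]
The integer $Z(F)$ is divisible by $q^\mu$.
\end{theoAx}

We show that the next digit takes each value rarely.

\begin{theo}\label{forms}
Let $n\geq1$ and $e\geq3$, with $(n,e)\neq(2,3)$. There is $\delta>0$ such that, for all $q$ and all $a\in\Z$, the proportion of forms $F$ satisfying $Z(F)/q^\mu\equiv a\bmod p$ is $O_{n,e}(p^{-\delta})$. In particular, all but a proportion $O_{n,e}(p^{-\delta})$ of the forms attain Ax's bound.
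\end{theo}

\begin{Remarks}\leavevmode
\begin{itemize}
\item The curves $y^2=x^3+t$ show that one cannot always take $M=1$ in Theorem \ref{general}, nor omit connectedness in Theorem \ref{dicho}.
\item Theorem \ref{forms} fails for quadrics and for cubic surfaces. Their monodromy is finite, and $Z(F)$ takes a bounded number of values on the smooth members.
\item The expected order of magnitude in Theorems \ref{curves} and \ref{forms} is $1/p$. We do not reach it: our exponent $\delta$ is explicit but very small. We give no rate of convergence in Theorem~\ref{general}.
\end{itemize}
\end{Remarks}

\subsection{Comparison of Theorems \ref{general}--\ref{forms} with previous results}

Modulo a fixed integer prime to $p$, the distribution of point counts follows from Chebotarev's theorem; see \cite[Chapter 9]{KS}, and \cite{Achter} for class numbers. Modulo $p$, the same method applies to the $p$-adic monodromy groups computed by Ekedahl \cite{Ekedahl} and by Achter and Pries \cite{AP}. It gives the limiting distribution as $q\to\infty$ with $p$ fixed. However, the degree of the relevant cover is a power of $p$ in order of magnitude, and the error term exceeds the main term when $q=p$.

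For $q=p$, Deligne's equidistribution theorem \cite{Weil2} gives a qualitative form of Theorem~\ref{curves} when $g\leq 2$, since $h(C)$ is then congruent to a sum of coefficients of size $O(p)$ of the $L$-polynomial. In higher genus, a coefficient of size $p^{g/2}$ is involved.

Concerning Theorem \ref{forms}, Zhu \cite{Zhu} studied the sharpness of bounds of Ax--Katz type for Zariski-generic coefficients, and Hou \cite{Hou} described the polynomials attaining Ax's bound by an explicit non-vanishing condition. That condition has degree at least $q-1$, so it does not control the proportion of exceptions over $\F_q$. Theorem \ref{general} has the shape of the theorem of Chatzidakis, van den Dries and Macintyre \cite{CDM} on definable sets, but the sets that it counts are not given by one first-order formula.

Our main tool is Stepanov's method \cite{Stepanov}. It was applied to polynomials of degree about $p$ satisfying a differential equation by Mit'kin \cite{Mitkin} and Heath-Brown \cite{HB}, for the truncated logarithm and exponential, and by Ghosh and Ward \cite{GW} for further special functions. Our zero estimate adapts to characteristic $p$ the use of Fuchs' relation in Shidlovsky's lemma, as in Bertrand and Beukers \cite{BB}.

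\subsection{Structure of the proofs}

In Section \ref{secStep}, we bound the number of $\F_q$-points at which a linear form in a solution of a Fuchsian system modulo $p$ vanishes, while its derivative along the monodromy algebra does not. In Section \ref{secRef}, we write the point count as a constant plus the trace of a horizontal matrix $\Psi$. In Section \ref{secTech}, we show that the first nonzero $p$-adic digit of $\Psi$ has degree $O(q)$. These facts are combined in Section \ref{secMain} to prove Theorems \ref{general} and \ref{dicho}. Sections \ref{secCurves} and \ref{secForms} treat curves and forms.

\section{Zeros of solutions of Fuchsian systems modulo $p$}\label{secStep}

Let $\Lambda$ be an integral domain of characteristic $0$, finitely generated over $\Z$. Let $\overline Y$ be a smooth projective curve over $\Lambda$ with geometrically connected fibres, $\infty$ a divisor of degree $b\geq1$ which is \'etale over $\Lambda$, and $Y:=\overline Y\setminus\infty$. Let $x:Y\to\mathbb{A}^1$ be \'etale and $\partial:=d/dx$. We fix a system
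\begin{equation}\label{system}
\partial u=\Gamma u,\qquad\Gamma\in M_r(\cO(Y)),
\end{equation}
which has regular singularities and rational exponents on the generic fibre.

Let $U=(U_1,\dots,U_r)$ be a column of variables. On polynomials in $U$ we have the derivation $\nabla$ and, for each $r\times r$ matrix $\xi$, a derivation denoted by the same letter:
$$
\nabla:=\partial+\sum_i(\Gamma U)_i\frac{\partial}{\partial U_i},\qquad\xi:=\sum_i(\xi U)_i\frac{\partial}{\partial U_i}.
$$
A space of polynomials is \emph{horizontal} if it is stable under $\nabla$. A space of matrices is \emph{horizontal} if it is stable under $\xi\mapsto[\nabla,\xi]=\partial\xi+\xi\Gamma-\Gamma\xi$.

In this section, $\g$ is the Lie algebra of the differential Galois group of \eqref{system}, in the intrinsic form of Katz \cite{Katz82}. It is a horizontal Lie algebra of matrices over the function field of the generic fibre, and it is a form of the Lie algebra of the monodromy group. We fix a basis $(\xi_i)$ of $\g$ with entries in $\cO(Y)$. After localizing $\Lambda$, the $\xi_i$ span a horizontal space on every fibre, which we still call $\g$. We use two standard facts.
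\begin{itemize}
\item[(G1)] If $K\supset\Lambda$ is an algebraically closed field, then every horizontal $K(Y)$-space of polynomials of bounded degree, or of matrices, is stable under $\g$. In particular, if $\g$ is absolutely simple, its only horizontal subspaces are $0$ and $\g$.
\item[(G2)] At all closed points of a dense open subset of $\Spec\Lambda$, the $p$-curvature of \eqref{system} lies in $\g$ (\cite[Proposition 9.3]{Katz82}).
\end{itemize}

A \emph{specialization} is a homomorphism $\Lambda\to\F$. Given one, we write $\cO:=\cO(Y_\F)$ and $\cO(A):=H^0(\overline Y_\F,A\infty)$.

\begin{theo}\label{Step}
Fix an integer $c\geq1$. Given a specialization, a power $q$ of $p$, a solution $u\in\cO(cq)^r$ of \eqref{system}, a polynomial $\ell$ of degree at most $1$ in $U$ with coefficients in $\cO(c)$, and one of the basis elements $\xi$ of $\g$, set
$$
T:=\{z\in Y(\F)\,:\,x(z)\in\F_q,\ \ell(z,u(z))=0,\ (\xi\ell)(z,u(z))\neq0\}.
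$$
\begin{itemize}
\item[$(i)$] For every $\varepsilon>0$, there is a dense open set $\Omega\subset\Spec\Lambda$ such that $\#T\leq\varepsilon q$ for all specializations in $\Omega$ and all $q,u,\ell,\xi$.
\item[$(ii)$] Assume that $\g$ is absolutely simple and that the $p$-curvature is nonzero at all closed points of a dense open subset of $\Spec\Lambda$. Then there is a dense open set $\Omega$ on which $\#T\ll qp^{-1/(40(r+1))}$, uniformly in $q,u,\ell,\xi$.
\end{itemize}
\end{theo}

\subsection{Proof of Theorem \ref{Step}}

We use a parameter $C_0$. It is a large fixed integer in case $(i)$, and it equals $\lfloor p^{1/(20(r+1))}\rfloor$ in case $(ii)$. Implied constants depend only on $c$ and the data over $\Lambda$, and not on $C_0$ or $q$. Both assertions follow from the estimate
\begin{equation}\label{goal}
\#T\ll q\,C_0^{-1/2}.
\end{equation}
Since $\Omega$ can exclude finitely many primes, we assume that $p$ is large and $C_0\leq p^{1/(20(r+1))}$. We set $A:=\lfloor p^{1/4}\rfloor$. For $1\leq C\leq C_0$, let $w=w_C$ be the number of monomials of degree at most $C$ in $U$. Then $w\leq(2C)^r$, so that
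\begin{equation}\label{sizes}
Cw\ll p^{1/20}\quad\text{and}\quad C^2w^4\ll p^{1/5}.
\end{equation}
We choose a constant $c_0$ such that $x$ and the entries of $\Gamma$ and of the $\xi_i$ lie in $\cO(c_0)$, and such that $\partial\cO(m)\subset\cO(m+c_0)$ for all $m\geq 0$. By Riemann--Roch, $m\ll\dim\cO(m)\ll m$ for $m\geq1$.

Let $y$ be a new variable, killed by $\nabla$ and the $\xi_i$. Let $K$ be an algebraic closure of $\F(y)$ and $L:=K(Y)$. Using the monomials, we identify the space $L[U]_C$ of polynomials of degree at most $C$ with $L^w$. The \emph{height} of a subspace $\cN\subset L^w$ with Pl\"ucker vector $\pi=(\pi_I)$ is
$$
h(\cN):=-\sum_{v\in\overline Y(K)}\min_I\operatorname{ord}_v\pi_I.
$$
If $\cN$ is spanned by vectors with entries in $\cO(m)\otimes K$, then $h(\cN)\leq wbm$. Conversely, by Riemann--Roch one can scale $\pi$ so that its coordinates lie in $\cO(m)\otimes K$ with $m\ll h(\cN)+1$. For each $I$ with $\pi_I\neq0$, the space $\cN$ has a basis whose entries are $0$ or $\pm\pi_J$ and whose submatrix indexed by $I$ is $\pi_I$ times the identity. We call it a \emph{Cramer basis}.

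Let $\cR:=\cO[y,U]$ and $\cR_C:=\cR\cap L[U]_C$. For $P\in\cR$, we define
$$
\ev P:=P(x^q,u)\in\cO\quad\text{and}\quad P^\Delta:=P(x,U)\in\cO[U].
$$
We have $\ev(\nabla P)=\partial(\ev P)$, and
\begin{equation}\label{diag}
(\ev P)(z)=P^\Delta(z,u(z))\quad\text{whenever }x(z)\in\F_q.
\end{equation}
We call $P$ a \emph{relation} if $\ev P=0$. Let $\cN_C$ be the smallest horizontal subspace of $L[U]_C$ containing all relations in $\cR_C$ with coefficients in $\cO(A)[y]$. We set
$$
s_C:=w_C-\dim_L\cN_C\quad\text{and}\quad\cM_C:=\{P^\Delta\,:\,P\in\cN_C\cap\cR_C\}.
$$
Finally, let $\chi(m,C)$ be the dimension over $\F$ of the space of functions $z\mapsto P(z,u(z))$ on $T$, where $P$ has degree at most $C$ in $U$ and coefficients in $\cO(m)$.

The proof rests on four lemmas, in which $1\leq C\leq C_0$ and the specialization lies in a suitable dense open set $\Omega$.

\begin{lemme}\label{Fuchs}
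A horizontal subspace of $L[U]_C$ of height at most $p^{1/2}$ has height $O(Cw)$. A horizontal subspace of $M_r(L)$ of height at most $p^{1/2}$ has height $O(1)$.
\end{lemme}

\begin{lemme}\label{stable}
A horizontal subspace of $L[U]_C$ of height at most $p^{1/2}$ is stable under $\g$.
\end{lemme}

\begin{lemme}\label{relations}
We have $h(\cN_C)\leq p^{1/2}$, and every element of $\cN_C\cap\cR_C$ is a relation. Moreover, the $\cO$-module $\cM_C$ contains $w_C-s_C$ linearly independent elements with coefficients in $\cO(A_1)$, where $A_1\ll C^2w^3$.
\end{lemme}

\begin{lemme}\label{Hilbert}
If $2C\leq C_0$ and $m\geq A$, then $\chi(m,C)\ll s_{2C}\,m/C$.
\end{lemme}

We first deduce \eqref{goal} from these lemmas. By Lemma \ref{relations}, we have $1\notin\cN_C$, so $1\leq s_C\leq(2C)^r$. Let $C$ run through the powers of $2$ between $C_0^{1/2}$ and $C_0/2$. There are at least $\frac12\log_2C_0-2$ of them, and the product of the ratios $s_{2C}/s_C$ is at most $(2C_0)^r$. Since $C_0$ is large, we can fix such a $C$ with $s_{2C}\leq2^{3r}s_C$.

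Choose $s_C$ monomials forming a basis of $L[U]_C/\cN_C$. For an integer $B\leq A$, consider their linear combinations $P$ with coefficients in $\cO(A)[y]$ of degree less than $B$ in $y$. These form an $\F$-space of dimension $\gg s_CAB$. We impose the linear conditions
\begin{equation}\label{conditions}
(\nabla^jP)^\Delta(z,u(z))=0\qquad(z\in T,\ 0\leq j<A).
\end{equation}
The coefficients of $(\nabla^jP)^\Delta$ lie in $\cO((2c_0+1)A)$. By Lemma \ref{Hilbert}, the rank of the system \eqref{conditions} is therefore $O(s_CA^2/C)$. Hence it has a solution $P\neq0$ for some $B\ll A/C$, and $B\leq A$ because $C$ is large.

We have $\ev P\neq0$, for otherwise $P$ would lie in $\cN_C$ by the definition of that space. By \eqref{diag} and \eqref{conditions}, the derivatives of $\ev P$ of order less than $A$ vanish on $T$. As $A<p$, each point of $T$ is a zero of order at least $A$. On the other hand, $\ev P\in\cO(A+c_0qB+cqC)$. Thus
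$$
\#T\ll\frac{q(B+C)}{A}+1\ll\frac qC,
$$
since $C^2\leq A$. This is \eqref{goal}.

\subsubsection{Proof of Lemma \ref{Fuchs}}
After localizing $\Lambda$, the module of linear forms in $U$ extends to a vector bundle $\mathcal{E}$ on $\overline Y$ on which $\nabla$ has logarithmic poles. The eigenvalues of its residues lie in a fixed finite subset of $\frac1e\Z$, for some integer $e\geq 1$.

Let $\cN\subset L[U]_C$ be horizontal, of dimension $n\geq 1$ and height at most $p^{1/2}$. Its Pl\"ucker vector spans a $\nabla$-stable line subbundle $\mathcal{L}$ of $\bigwedge^n\big(\bigoplus_{j\leq C}\operatorname{Sym}^j\mathcal{E}\big)$ on $\overline Y_K$. At each point of $\infty$, this bundle and the lattice given by the monomials differ by poles of order $O(Cw)$. Hence $\deg\mathcal{L}=-h(\cN)+O(Cw)$. Each residue of $\nabla$ on $\mathcal{L}$ is a sum of at most $Cn$ eigenvalues of a residue on $\mathcal{E}$. By the residue theorem, the sum of these residues equals $-\deg\mathcal{L}$ in $K$. So $e\,h(\cN)$ is congruent modulo $p$ to an integer which is $O(Cw)$. Both integers are less than $p/2$ in absolute value, so they are equal.

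The second assertion follows in the same way, with the bundle $\bigwedge^n\End\mathcal{E}^\vee$.

\subsubsection{Proof of Lemma \ref{stable}}
Let $\cN$ be such a subspace. By Lemma \ref{Fuchs}, it has a Pl\"ucker vector $\pi$ and a basis with entries in $\cO(A_0)\otimes K$, where $A_0\ll Cw$.

In case $(i)$, we can take $A_0$ independent of $p$, and so large that $H^0(\overline Y,A_0\infty)$ commutes with base change. The $w$-tuples of vectors with entries in this module form a scheme of finite type over $\Lambda$. The condition that their span over the function field be horizontal but not stable under all the $\xi_i$ is constructible, since it is expressed by the vanishing and non-vanishing of minors. By Chevalley's theorem, the image of this locus in $\Spec\Lambda$ is constructible. By (G1) it does not contain the generic point, so it misses a dense open set.

In case $(ii)$, let $\mathfrak{h}:=\{\eta\in\g\otimes L:\eta\cN\subset\cN\}$. This space is horizontal, because $\g$ and $\cN$ are. It is defined by the condition that $\eta\pi$ be proportional to $\pi$. That is a linear system in at most $r^2$ unknowns with coefficients in $\cO(2A_0+c_0)\otimes K$. Hence $h(\mathfrak{h})\ll Cw$, and Lemma \ref{Fuchs} with \eqref{sizes} gives $h(\mathfrak{h})\ll1$. This bound does not depend on $C$. By (G1) and the constructibility argument above, there is a dense open set, independent of $C$, on which every horizontal subspace of $\g$ with this bounded height is $0$ or $\g$.

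It remains to see that $\mathfrak{h}\neq0$. The operator $\nabla^p$ is a derivation which vanishes on $L$. It is the derivation attached to the $p$-curvature matrix, up to sign. It preserves $\cN$, it lies in $\g$ by (G2), and it is nonzero by hypothesis. Thus $\mathfrak{h}=\g\otimes L$.

\subsubsection{Proof of Lemma \ref{relations}}
The space $\cN_C$ is spanned by the $\nabla^jP$, where $j<w$ and $P$ is a relation with coefficients in $\cO(A)[y]$. So it has a basis $P_1,\dots,P_n$ made of relations with coefficients in $\cO(A+c_0w)[y]$. With $A_2:=w(A+c_0w)$, we get $h(\cN_C)\leq bA_2\leq p^{1/2}$.

The map $\ev$ is injective on $\cO(A_2)[y]$. Indeed, fix $z\in Y(\F)$ and write an element as $\sum_ja_j(y-x(z)^q)^j$ with $a_j\in\cO(A_2)$. Its image is $\sum_ja_j(x-x(z))^{qj}$. A nonzero $a_j$ vanishes at $z$ to order at most $bA_2<q$, so the nonzero terms have distinct orders at $z$.

Now let $P\in\cN_C\cap\cR_C$. By Cramer's rule, $aP=\sum_ia_iP_i$, where $a_i\in\cO[y]$ and $a\in\cO(A_2)[y]$ is a nonzero minor. Since $\ev a\neq0$, we obtain $\ev P=0$.

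We turn to the last assertion. By Lemma \ref{Fuchs}, $\cN_C$ is spanned by its elements with coefficients in $\cO(A_0)\otimes K$, for some $A_0\ll Cw$, and $A_0\leq A$. These elements are the solutions of linear equations over $\F(y)$. By what precedes, $\cN_C$ is therefore spanned by the kernel of the $\F(y)$-linear map
$$
\ev:\cO(A_0)^w\otimes\F(y)\longrightarrow\F(Y),
$$
where $y$ acts on $\F(Y)$ as $x^q$. The source has dimension $O(Cw^2)$, and $\cO(A_0)^w$ is mapped into $\cO(A_3)$, where $A_3:=A_0+cqC$.

The direct image of $\cO_{\overline Y}(A_3\infty)$ under $x^q:\overline Y_\F\to\mathbb{P}^1$ is a sum of line bundles $\cO_{\mathbb{P}^1}(e_i)$. The pull-back of $\cO_{\mathbb{P}^1}(1)$ has degree at least $q$, so $e_i\leq bA_3/q\ll C$. Hence, in a suitable $\F(y)$-basis of $\F(Y)$, the coordinates of the elements of $\cO(A_3)$ are polynomials of degree $O(C)$ in $y$. By Cramer's rule, the kernel is spanned by vectors of degree $O(C^2w^2)$ in $y$.

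Extract a basis of $\cN_C$ from these vectors and expand its Pl\"ucker vector as
$$
\pi=\sum_{j\geq j_0}(y-x)^j\pi^{(j)},\qquad\pi^{(j_0)}\neq0.
$$
The coordinates of $\pi$ lie in $\cO(wA_0)[y]$ and have degree $O(C^2w^3)$ in $y$. So those of the $\pi^{(j)}$ lie in $\cO(A_1)$ with $A_1\ll C^2w^3$. Choose $I$ with $\pi^{(j_0)}_I\neq0$ and form the Cramer basis attached to $\pi/(y-x)^{j_0}$ and $I$. It lies in $\cN_C\cap\cR_C$. Its image under $P\mapsto P^\Delta$ is linearly independent and has coefficients in $\cO(A_1)$.

\subsubsection{Proof of Lemma \ref{Hilbert}}
By Lemmas \ref{stable} and \ref{relations} and by \eqref{diag}, the module $\cM_{2C}$ is stable under $\xi$, and its elements vanish at $(z,u(z))$ for all $z\in T$.

Let $\mathcal{W}$ be the space of polynomials of degree at most $2C$ with coefficients in $\cO(m')$, where $m':=m+cC$. Multiplying the elements given by Lemma \ref{relations} for $2C$ by $\cO(m'-A_1)$, and using \eqref{sizes}, we get
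$$
\dim\mathcal{W}/(\mathcal{W}\cap\cM_{2C})\leq s_{2C}\dim\cO(m')+w_{2C}\,bA_1\ll s_{2C}\,m.
$$

Choose a space $\mathcal{V}$ of polynomials which maps isomorphically onto the space of functions defining $\chi(m,C)$. It suffices to show that the map
$$
\mathcal{V}^{C+1}\longrightarrow\mathcal{W}/(\mathcal{W}\cap\cM_{2C}),\qquad(P_0,\dots,P_C)\longmapsto\sum_{i=0}^C\ell^iP_i
$$
is injective. Suppose that a nonzero tuple lies in its kernel, and let $j$ be the least index with $P_j\neq0$. Then $\xi^j\big(\sum_i\ell^iP_i\big)$ belongs to $\cM_{2C}$ and is congruent to $j!\,(\xi\ell)^jP_j$ modulo $\ell$. At the points $(z,u(z))$, $z\in T$, we have $\ell=0$ and $\xi\ell\neq0$. Since $j<p$, the polynomial $P_j$ vanishes at all these points, contrary to the choice of $\mathcal{V}$. This proves Lemma \ref{Hilbert}, and with it Theorem~\ref{Step}.

\section{A $p$-adic reformulation of Theorems \ref{general} and \ref{dicho}}\label{secRef}

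\subsection{Reduction to a smooth situation}\label{secDatum}

A subscheme of $S$ whose generic fibre has dimension less than $d$ has $O(q^{d-1})$ points for large $p$. We may therefore treat each $d$-dimensional component of $S_\Q$ separately, give it its reduced structure, replace it by a dense open subscheme $S_0$, and invert an integer $N$. We arrange the following three conditions.

\begin{itemize}
\item[$(a)$] There are smooth projective $S_0$-schemes $X^+$ and $X^-$ such that
$$
\#X_s(\F_q)=\#X_s^+(\F_q)-\#X^-_s(\F_q)\qquad(s\in S_0(\F_q)).
$$
Their Hodge and de Rham cohomology sheaves are free. We write $H$ for the sum of all the $H^i_{\rm dR}(X^\pm/S_0)$, with the Gauss--Manin connection, and $\g$ for the Lie algebra of its monodromy group.
\item[$(b)$] There is a finite \'etale Galois cover $S'\to S_0$, with group $G$, such that $S'$ has geometrically connected fibres over $R=\cO_E[1/N]$ for a number field $E$, and
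\begin{equation}\label{decomp}
H|_{S'}\simeq\cO_{S'}^{\,m_0}\oplus\bigoplus_\lambda V_\lambda^{m_\lambda}
\end{equation}
as connections, with all $m_\lambda\geq1$. The $V_\lambda$ are free, and their complex fibres are nontrivial, irreducible and pairwise non-isomorphic $\g$-modules.
\item[$(c)$] There is a finite \'etale map $t=(t_1,\dots,t_d)$ from $S_0$ to $\mathcal{U}:=\Spec\Z[1/N][t,1/D]$, where $D$ is nonconstant and the coefficient of $t_1^{\deg D}$ in $D$ is invertible.
\end{itemize}

For $(a)$, resolution of singularities shows that the class of the generic fibre in the Grothendieck ring of varieties is a difference of classes of smooth projective schemes. This identity spreads out. For a smooth family, we take $X^+=X$ and $X^-=\emptyset$.

For $(b)$, the monodromy representation is semisimple \cite[4.2.6]{Hodge2}, and the monodromy group becomes connected on a finite \'etale cover. This cover, and a decomposition of $H$ on it into irreducible connections, are defined over a number field. We take for $S'$ a Galois closure over $S_0$. If the family is smooth with connected monodromy, we take $S'=S_0\times\Spec R$.

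Condition $(c)$ follows from Noether normalization, generic smoothness and a final linear change of the $t_i$.

We set $V:=\bigoplus_\lambda V_\lambda$. We write its horizontal sections as the columns $v$ satisfying $\partial_iv=\Gamma_iv$, where $\partial_i:=\partial/\partial t_i$ and the $\Gamma_i$ are block diagonal.

\subsection{The trace formula}

The map $t_i\mapsto t_i^q$ extends uniquely to a lift $\sigma$ of the $q$-th power Frobenius on the $p$-adic completions of $S_0$ and $S'$. It commutes with $G$, and we extend it $W$-linearly. Crystalline cohomology provides a horizontal map $\sigma^*H\to H$. We multiply it by $\pm(-1)^i$ on $H^i_{\rm dR}(X^\pm/S_0)$ and write $\Phi$ for the matrix of the resulting map. By the crystalline trace formula \cite{Berthelot},
\begin{equation}\label{trace}
\#X_s(\F_q)=\tr\Phi(\tilde s)\qquad(s\in S_0(\F_q)),
\end{equation}
where $\tilde s$ is the lift of $s$ above the Teichm\"uller lift of $t(s)$.

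By a \emph{sheet} we mean a pair $(\gamma,Z)$, where $\gamma\in G$ and $Z$ is a component of $S'_\F$ stable under $\rho:=\gamma^{-1}\circ\sigma$. The set $Z^\rho$ of fixed points of $\rho$ in $Z(\F)$ is the set of $\F_q$-points of a form of $Z$. Hence, by the Lang--Weil estimate,
\begin{equation}\label{LW}
\#Z^\rho=q^d+O(q^{d-1/2}).
\end{equation}
The points of $Z^\rho$ lie above $S_0(\F_q)$. Conversely, each $s\in S_0(\F_q)$ has $\#G$ preimages in $S'(\F)$, and each of them belongs to $Z^\rho$ for exactly one sheet.

Fix a sheet, and work on the component of the $p$-adic completion of $S'_W$ which reduces to $Z$. Since $H$ comes from $S_0$, we have $\rho^*H=\sigma^*H$. In a basis adapted to \eqref{decomp}, the matrix of the map $\rho^*H\to H$ is $Q^{-1}\Phi\,\rho^*(Q)$, where $Q$ is a fixed invertible matrix over $\cO(S')$. Let $\Psi_\lambda$ be the sum of its $m_\lambda$ diagonal blocks of type $V_\lambda$, and let $\Psi_0$ be the sum of its $m_0$ diagonal entries of trivial type. Each diagonal block is a horizontal map. Therefore $d\Psi_0=0$, and the block diagonal matrix $\Psi:=\bigoplus_\lambda\Psi_\lambda$ satisfies
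\begin{equation}\label{horizontal}
\partial_i\Psi=\Gamma_i\Psi-q\,t_i^{q-1}\,\Psi\,\rho^*(\Gamma_i).
\end{equation}
As $Z$ is integral, Taylor expansion at a $W$-point is injective, so $\Psi_0$ is a constant in $W$. The lift $\tilde z$ of $z\in Z^\rho$ above the Teichm\"uller lift of $t(z)$ is fixed by $\rho$. So \eqref{trace} gives, for the image $s$ of $z$,
\begin{equation}\label{reform}
\#X_s(\F_q)=\Psi_0+\tr\Psi(\tilde z).
\end{equation}

\section{A technical lemma}\label{secTech}

Let $\overline S{}'$ be the normalization of $\mathbb{P}^d_{\Z[1/N]}$ in $S'$. Let $\mathcal{D}$ be the pull-back to $\overline S{}'$ of the sum of the divisor $D=0$ and the hyperplane at infinity. After enlarging $N$, the geometric fibres of $\overline S{}'$ are normal. A regular function on $Z$ has \emph{degree at most $m$} if its polar divisor on the closure of $Z$ is at most $m\mathcal{D}$.

\begin{lemme}\label{degree}
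Fix $k\geq1$. Let $p$ be large, let $q$ be any power of $p$, and suppose that $\Psi\equiv0\bmod p^j$ on a sheet, with $0\leq j<k$. Then the entries of $p^{-j}\Psi\bmod p$ have degree $O(q)$, with a constant depending only on the family and on $k$.
\end{lemme}

The proof compares $\sigma$ with a Frobenius lift adapted to the boundary, as Kedlaya and Tuitman \cite{KT} do over the projective line.

\begin{proof}
For each component of $\mathcal{D}_\Q$, choose an affine neighbourhood $\Sigma\subset\overline S{}'$ of its generic point, with \'etale coordinates $z_1,\dots,z_d$ over $\Z[1/N]$, such that $\Sigma^\circ:=\Sigma\cap S'$ is the locus $z_1\neq0$. We are free to shrink $\Sigma$ around this generic point. For large $p$, every boundary divisor of $\overline S{}'_\F$ meets one of these charts. We call an element of $\cO(\Sigma^\circ)/p^k$ \emph{moderate} if it lies in $z_1^{-m}\cO(\Sigma)/p^k$ with $m=O(q)$. A bounded number of sums and products preserves this property. The module $\cO(\Sigma^\circ)/\cO(\Sigma)$ has no $p$-torsion, so it suffices to prove that the entries of $\Psi$ are moderate. By the definition of $\Psi$, this reduces to two claims.

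\emph{First, $\sigma^*(f)$ is moderate for $f$ in any fixed finite subset of $\cO(\Sigma^\circ)$.} Let $P\in\Z[t][X]$ be an irreducible polynomial with $P(t,f)=0$. Shrink $\Sigma$ so that $\partial_XP(t,f)$ is invertible on $\Sigma^\circ$. Then $\sigma^*(f)$ is the root of $P(t^q,X)$ which is congruent to $f^q$ modulo $p$. It is obtained modulo $p^k$ from $f^q$ by $k$ steps of the iteration
$$
X\longmapsto X-P(t^q,X)/\partial_XP(t,f)^q,
$$
and each step preserves moderate elements.

\emph{Second, the entries of $\Phi$ are moderate.} By resolution of singularities, after shrinking $\Sigma$ and enlarging $N$, the families $X^\pm$ over $\Sigma^\circ$ extend to projective log smooth schemes over $\Sigma$, where $\Sigma$ has the log structure given by $z_1=0$. Their logarithmic de Rham cohomology $H_{\log}$ is a finite $\cO(\Sigma)$-module with $H_{\log}[1/z_1]=H|_{\Sigma^\circ}$. Its $p$-adic completion is log crystalline cohomology \cite[Theorem 6.4]{Kato}. The lift $\sigma_0:z_i\mapsto z_i^q$ respects the log structure, so the $\sigma_0$-linear Frobenius $\varphi_0$ of $H$ preserves the image of this completion. That image and the lattice spanned by the chosen basis of $H$ differ by bounded powers of $z_1$. Hence the matrix of $\varphi_0$ is moderate. The $\sigma$-linear Frobenius $\varphi$ is given by Taylor's formula
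$$
\varphi(v)=\sum_{\mathbf{n}\in\mathbb{N}^d}\ \prod_{i=1}^d\frac{(\sigma^*(z_i)-z_i^q)^{n_i}}{n_i!}\ \varphi_0\big(\nabla_{\partial/\partial z_1}^{n_1}\cdots\nabla_{\partial/\partial z_d}^{n_d}v\big).
$$
Let $v$ be a basis vector and $p>2k$. The terms with $n_1+\dots+n_d\geq2k$ vanish modulo $p^k$, because $\sigma^*(z_i)\equiv z_i^q\bmod p$. The other terms are moderate by the first claim.
\end{proof}

\section{Proof of Theorems \ref{general} and \ref{dicho}}\label{secMain}

\subsection{Application of Theorem \ref{Step}}

We keep the data of Section \ref{secDatum}.

\begin{propo}\label{anti}
Fix $c\geq1$. There is a function $\varepsilon(p)$ tending to $0$ with the following property. Let $p$ be large, let $Z$ be a component of $S'_\F$, and let $u$ be a nonzero section of $\bigoplus_\lambda\End V_\lambda$ on $Z$ whose entries have degree at most $cq$ and which satisfies $\partial_iu=\Gamma_iu$ for all $i$. Then, for all $\alpha\in\F$,
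$$
\#\{z\in Z(\F)\,:\,t(z)\in\F_q^d,\ \tr u(z)=\alpha\}\leq\varepsilon(p)\,q^d.
$$
If $\g$ is simple, one can take $\varepsilon(p)=O(p^{-1/(40(r+1))})$, where $r:=\sum_\lambda(\operatorname{rank}V_\lambda)^2$.
\end{propo}

\begin{proof}
\emph{Step 1: the zeros of $u$.} If $u(z)=0$, the differential equations show that all partial derivatives of $u$ vanish at $z$. So each entry of $u$ vanishes there to order at least $p$. Take the norm of a nonzero entry from $Z$ to $\mathcal{U}_\F$ and clear the powers of $D$ in its denominator. We obtain a nonzero polynomial of degree $O(q)$ which vanishes to order at least $p$ at $t(z)$. The multiplicities of a nonzero polynomial of degree $m$ at the points of $\F_q^d$ sum to at most $mq^{d-1}$ (see \cite{DKSS}). Hence $u$ vanishes at only $O(q^d/p)$ of the points under consideration.

\emph{Step 2: the other points.} Realize $\g$ as a horizontal bundle of Lie algebras in $\bigoplus_\lambda\End V_\lambda$. We may assume that it is free, with basis $(\xi_i)$, since shrinking $S'$ discards $O(q^{d-1})$ points. By $(b)$ and the density theorem, the products $\xi_{i_1}\cdots\xi_{i_m}$ with $1\leq m\leq r$ span $\bigoplus_\lambda\End V_\lambda$ at every point of characteristic $0$. They therefore do so at every point of large characteristic. So, if $\tr u(z)=\alpha$ and $u(z)\neq0$, there is such a product with
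$$
\tr(\xi_{i_1}\cdots\xi_{i_m}u)(z)\neq0.
$$
Choose it with $m$ minimal. Let $U$ be a block diagonal matrix of $r$ variables, and set
$$
\xi:=\xi_{i_m},\qquad\ell:=\begin{cases}\tr U-\alpha&\text{if }m=1,\\ \tr(\xi_{i_1}\cdots\xi_{i_{m-1}}U)&\text{if }m\geq2.\end{cases}
$$
Then $\ell(z,u(z))=0$ and $(\xi\ell)(z,u(z))\neq0$. For a given $\alpha$, the number of possible pairs $(\ell,\xi)$ is bounded.

\emph{Step 3: restriction to curves.} Let $\Lambda$ be a localization of $R[t_2,\dots,t_d]$ at a suitable nonzero element, let $Y$ be the restriction of $S'$ to $\Spec\Lambda$, and let $x:=t_1$. By $(c)$, all fibres of the projection $\mathcal{U}_{\mathbb{C}}\to\mathbb{A}^{d-1}_{\mathbb{C}}$ are nonempty, smooth and connected. So the fundamental group of a general fibre surjects onto that of $\mathcal{U}_{\mathbb{C}}$ (\cite[Lemma 1.5]{Nori}). Consequently, $Y$ has geometrically connected fibres, and $H$ has the same monodromy group on them as on $S'$. We choose $\Lambda$ so that $Y$ has a compactification $\overline Y$ as in Section \ref{secStep}, mapping to $\overline S{}'$.

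The equation $\partial_1U=\Gamma_1U$ is a system of rank $r$. It has regular singularities and rational exponents \cite{Katz70}, and its Lie algebra is $\g$ acting by left multiplication. Restricted to a fibre of $Y$, the matrix $u$ is a solution with poles of order $O(q)$. For a dense open set $\Omega\subset\Spec\Lambda$ and large $p$, the fibres outside $\Omega$ contain $O_\Omega(q^{d-1})$ of our points. We apply assertion $(i)$ of Theorem \ref{Step} on each of the at most $q^{d-1}$ remaining fibres. This proves the first assertion.

\emph{Step 4: the simple case.} It remains to check that the $p$-curvature is nonzero, as required in assertion $(ii)$ of Theorem \ref{Step}. The Kodaira--Spencer map of $H$ is nonzero on the generic fibre of $Y$. Otherwise the Hodge filtration would be horizontal, so the monodromy would preserve both a lattice and a positive definite Hermitian form, and $\g$ would be zero. The Kodaira--Spencer map is thus nonzero over a dense open subset of $\Spec\Lambda$. By \cite[Theorem 3.2]{Katz72}, the inverse Cartier isomorphism identifies its Frobenius pull-back, up to sign, with the map induced by the $p$-curvature on the graded pieces of the conjugate filtration. So $H$ has nonzero $p$-curvature there. By \eqref{decomp}, the same holds for $V$.
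\end{proof}

\subsection{End of the proofs}\label{secEnd}

Fix $k$, let $p$ be large, and consider a sheet $(\gamma,Z)$. There are two cases.

If $\Psi\equiv0\bmod p^k$, then \eqref{reform} shows that the point count is constant modulo $p^k$ on $Z^\rho$.

Otherwise, let $p^j$ be the exact power of $p$ dividing $\Psi$, so that $j<k$, and set $u:=p^{-j}\Psi\bmod p$. By \eqref{horizontal} and Lemma \ref{degree}, the matrix $u$ satisfies the hypotheses of Proposition~\ref{anti}. By \eqref{reform}, the congruence $\#X_s(\F_q)\equiv a\bmod p^k$ leaves at most one possible value for $\tr u(z)$. It therefore holds at no more than $\varepsilon(p)q^d$ points of $Z^\rho$.

In view of \eqref{LW}, the congruence holds at either $(1+o(1))q^d$ or $o(q^d)$ points of each sheet. Summing over the sheets and dividing by $\#G$ proves Theorem \ref{general}. One can take for $M$ the product of the orders of the groups $G$ attached to the $d$-dimensional components of $S_\Q$.

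Under the hypotheses of Theorem \ref{dicho}, we have $S'=S_0\times\Spec R$. Then $Z^\rho$ maps bijectively onto $S_0(\F_q)$ for every sheet, and the two cases above are assertions $(i)$ and $(ii)$. The last statement of Theorem \ref{dicho} follows from that of Proposition \ref{anti}.

\section{Proof of Theorem \ref{curves}}\label{secCurves}

In cases $(b)$ and $(c)$, we take for $S$ the space of equations. In case $(a)$, we take the scheme of smooth tricanonically embedded curves \cite{DM}. An isomorphism class $C$ then corresponds to $\#\mathrm{PGL}_{5g-5}(\F_q)/\#\mathrm{Aut}(C)$ points of $S(\F_q)$, and $\#\mathrm{Aut}(C)$ is bounded in terms of $g$. In all cases it thus suffices to bound $\nu_{q,1}(a)$ for the relative Jacobian $X\to S$.

In each case, $S$ has smooth and geometrically connected fibres, and the monodromy group on $H^1$ is $\mathrm{Sp}_{2g}$ (see \cite[Chapter 10]{KS} and \cite{Beauville}). It is connected and $\g$ is simple. Moreover, the generic curve is ordinary in every odd characteristic: see \cite{GP} for $(b)$, and hence for $(a)$, and \cite{Illusie} for $(c)$. By Section \ref{secEnd}, we only need to show that $\Psi\not\equiv0\bmod p$.

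We have $H=\bigoplus_i\bigwedge^iH^1$. Let $V_\lambda\subset\bigwedge^gH^1$ be the primitive part, that is, the kernel of the product with the polarization class. It is a nontrivial irreducible representation of $\mathrm{Sp}_{2g}$ which occurs exactly once in $H$. For large $p$, its fibres modulo $p$ contain $\bigwedge^gI$ for every Lagrangian subspace $I$. Up to sign, $\Psi_\lambda$ is the $g$-th exterior power of the $q$-Frobenius $\varphi$ of $H^1$, restricted and projected to the primitive part.

At an ordinary point, the reduction of $\varphi$ has rank $g$. Its kernel is the Hodge filtration and its image is the conjugate filtration, and both are Lagrangian. Let $I$ be a Lagrangian complement of the kernel. Then $\bigwedge^g\varphi$ maps the primitive line $\bigwedge^gI$ isomorphically onto the primitive line $\bigwedge^g\operatorname{im}\varphi$. Hence $\Psi_\lambda\not\equiv0\bmod p$, which proves Theorem \ref{curves}.

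\section{Proof of Theorem \ref{forms}}\label{secForms}

We may assume that $p$ is large. Singular forms have proportion $O(1/q)$, so we work with the universal smooth hypersurface of degree $e$ in $\mathbb{P}^{n+1}$. Its cohomology is the sum of trivial connections and of the primitive part $V$ of $H^n$. Under our hypotheses on $(n,e)$, the monodromy group of $V$ is the full symplectic group for odd $n$, and the full orthogonal group, on a space of dimension greater than $4$, for even $n$ (see \cite[4.4]{Weil2} and \cite{Beauville}). So $\g$ is simple and acts irreducibly on $V$. The conditions of Section \ref{secDatum} therefore hold with $S'=S_0$.

Let $\Phi_q$ be the matrix of the $q$-Frobenius on $V$, without the sign. The hypersurface $F=0$ has $1+q+\dots+q^n+(-1)^n\tr\Phi_q(\tilde s)$ points, where $s$ is the point of $S_0(\F_q)$ given by $F$. Hence
\begin{equation}\label{cone}
Z(F)=q^{n+1}+(-1)^n(q-1)\tr\Phi_q(\tilde s).
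\end{equation}
The least $i$ with $h^{i,n-i}_{\rm prim}\neq0$ is $\mu$, and $\mu\leq n$. By Mazur's theorem \cite{Mazur}, $\Phi_p$ is divisible by $p^\mu$. Set $u_1:=p^{-\mu}\Phi_p\bmod p$. By \eqref{horizontal} it satisfies $\partial_iu_1=\Gamma_iu_1$, and by Lemma \ref{degree} with $k=\mu+1$ its entries have degree $O(p)$. It follows that $\Phi_q$ is divisible by $q^\mu$ and that
$$
u:=q^{-\mu}\Phi_q\bmod p=u_1(t)\,u_1(t^p)\cdots u_1(t^{q/p}).
$$
This matrix satisfies $\partial_iu=\Gamma_iu$, and its entries have degree $O(p+p^2+\dots+q)=O(q)$. By Illusie's theorem \cite{Illusie}, the generic hypersurface is ordinary, so $\mu$ is a slope of its primitive cohomology. Hence $u\neq0$.

Finally, \eqref{cone} gives $Z(F)/q^\mu\equiv(-1)^{n+1}\tr u(s)\bmod p$. Theorem \ref{forms} now follows from Proposition \ref{anti}.

\end{document}
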